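\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Spectral rigidity for the round sphere\\ among quarter-pinched manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove, in every dimension, that a closed quarter-pinched Riemannian
manifold with the scalar Laplace spectrum of a round sphere is isometric
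to it. The same holds for every compact rank-one symmetric space, and a
quarter-pinched manifold isospectral to a spherical space form has constant
curvature. For spheres and space forms, the pinching may be replaced by
either of the one-sided bounds $\Ric\geq n-1-\varepsilon$ and
$\Ric\leq n-1+\varepsilon$, where $\varepsilon>0$ is an absolute constant.
In dimensions above six the traceless Ricci tensor enters the second heat
coefficient with a negative sign. We dominate this term by the Weyl tensor
and the variance of the scalar curvature, using a dual form of the second
Bianchi identity. Periodicity of the geodesic flow then identifies the
projective spaces. The problem for $S^n$, $n\geq7$, with no curvature
hypothesis remains open.
\end{abstract}

\section{Introduction}

All manifolds are smooth, closed and connected, of dimension $n\geq2$.
They need not be orientable. We write $\Spec(M)$ for the eigenvalues of
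the nonnegative Laplacian $\Delta$ on functions, with multiplicities.
The symbols $R$, $W$, $\Ric$, $s$ and $K$ denote the curvature tensor, the
Weyl tensor, and the Ricci, scalar and sectional curvatures. We call $M$
\emph{quarter-pinched} if
\[
 0<\max_M K\leq4\min_M K .
\]
Equality is allowed, so every compact rank-one symmetric space is
quarter-pinched.

Let $G_{ijkl}=g_{ik}g_{jl}-g_{il}g_{jk}$, and let $\kappa$ be the mean
value of $s/(n(n-1))$. Put
\begin{equation}\label{notation}
 T=R-\kappa G,\qquad B=\Ric-(n-1)\kappa g,\qquad
 \sigma=\tr B,\qquad E=B-\frac{\sigma}{n}g .
\end{equation}
Thus $E$ is the traceless Ricci tensor, and $\sigma$ is the scalar
curvature minus its mean. The pointwise norm $|\cdot|$ is computed from
all components in an orthonormal frame. The $L^2$ norm and inner product
are $\|\cdot\|$ and $\ip{\cdot}{\cdot}$. From the expansion
\[
 \Tr e^{-t\Delta}\sim(4\pi t)^{-n/2}(a_0+a_1t+a_2t^2+\cdots)
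\]
one reads off $n$, the volume $a_0$, the number $\kappa$, and the
\emph{defect}
\begin{equation}\label{defect}
 \cD=180\,a_2-36\,c_n\frac{a_1^2}{a_0},\qquad
 c_n=\frac52-\frac1n+\frac2{n(n-1)} .
\end{equation}
The defect vanishes for metrics of constant curvature.

\begin{theorem}\label{main}
Let $M$ be a quarter-pinched manifold of any dimension.
\begin{enumerate}
\item If $M$ is isospectral to a manifold of constant curvature $1$,
then $M$ has constant curvature $1$.
\item If $\Spec(M)=\Spec(X)$, where $X$ is a round sphere or any other
compact rank-one symmetric space, then $M$ is isometric to $X$.
\end{enumerate}
\end{theorem}

The second theorem places no bound on the sectional curvature or on the
Weyl tensor.

\begin{theorem}\label{ricci}
There is a constant $\varepsilon>0$, independent of $n$, with the following
property. Let $M^n$ be isospectral to a manifold of constant curvature $1$,
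and suppose that one of the conditions
\[
 \Ric\geq(n-1-\varepsilon)g,\qquad
 \Ric\leq(n-1+\varepsilon)g,\qquad
 |E|\leq\varepsilon n
\]
holds on all of $M$. Then $M$ has constant curvature $1$. If
$\Spec(M)=\Spec(S^n)$, then $M$ is isometric to $S^n$.
\end{theorem}

Both theorems assume a curvature bound on the unknown metric. We do not
prove that $S^n$ is determined by its spectrum among all closed manifolds.
Section~\ref{sec:consequences} explains why our inequalities cannot hold
without some such bound.

Theorem~\ref{main} rests on the following inequality.

\begin{theorem}\label{inequality}
Every quarter-pinched manifold of dimension $n\geq7$ satisfies
\begin{equation}\label{mainineq}
 \frac{103}{100}\,\|E\|^2\leq
 \frac{n(n-2)}{(n-3)^2}\,\|W\|^2+\frac52\,\|\sigma\|^2 ,
\end{equation}
and consequently $\cD\geq\frac1{100}\|R-\kappa G\|^2$.
\end{theorem}

The argument falls into four steps.
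\begin{enumerate}
\item \emph{From the Bianchi identity to a dual problem.}
Vanishing of $\cD$ equates a multiple of $\|E\|^2$ with a positive
combination of $\|W\|^2$ and $\|\sigma\|^2$. To bound $E$, we pair the
second Bianchi identity with the exterior derivative of a trace-free
symmetric tensor $h$. This expresses $\ip{E}{\cL h}$, for a Laplace-type
operator $\cL$, through $\ip WP$ and $\ip\sigma u$. Here $P$ and $u$ are
combinations of second derivatives of $h$, and we compute their norms
exactly.

\item \emph{From quarter pinching to constant curvature.}
Positive curvature makes $\cL$ invertible, and we take $h=\cL^{-1}E$.
Under quarter pinching, each curvature term in $\|P\|^2$ and $\|u\|^2$
grows with $n$ no faster than the lower bound on $\cL$ can compensate.
The estimate reduces to the maximum of one quadratic polynomial on $[0,1]$.

\item \emph{From a one-sided Ricci bound to constant curvature.}
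Here we truncate $E$ and invert $\nabla^*\nabla+n$. The resulting tensor
$h$ is pointwise small, even where the curvature is large. Interpolation
then controls the same terms using only the $L^2$ norm of the curvature.

\item \emph{From periodic geodesic flow to the projective spaces.}
The eigenvalues of a projective space force all geodesics of $M$ to close.
Weinstein's volume formula shows that the universal cover is not a
topological sphere, and Berger's rigidity theorem makes it symmetric.
\end{enumerate}

The sphere case of Theorem~\ref{main} needs only
Sections~\ref{sec:heat}--\ref{sec:pinched}. Section~\ref{sec:ricci} is
independent of Section~\ref{sec:pinched}. Spectral information beyond
$a_0,a_1,a_2$ is used for the projective spaces in
Section~\ref{sec:projective}, and in Tanno's theorem, which we quote for
$n\leq6$.

\section{Background and comparison with earlier work}\label{sec:history}

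Whether the round sphere is determined by its scalar spectrum is one of
the oldest questions in spectral geometry. The first heat coefficients
were computed by McKean--Singer and Berger \cite{MS,BergerSpec}; see also
\cite{BGM}. Berger used them to detect constant curvature in dimensions
two and three. Tanno \cite{Tanno73} proved that, for $n\leq6$, a manifold
isospectral to one of constant positive curvature has the same constant
curvature. His proof uses only the ratios $a_j/a_0$, so passage to the
orientation cover removes any orientability assumption. Patodi
\cite{Patodi} obtained the conclusion in all dimensions from the spectra
on functions and one-forms together.

For the scalar spectrum and $n\geq7$, the closest earlier result is
Tanno's local theorem of 1980 \cite{Tanno80}: a metric isospectral to the
round sphere is round if it is sufficiently close to a metric of constant
curvature. Local theorems for flat and hyperbolic metrics are due to
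Kuwabara and Sharafutdinov \cite{Kuwabara,Sharafutdinov}.
Lin--Schmidt--Sutton \cite[Introduction]{LSS} noted in 2019 that there had
been no progress on high-dimensional spheres since Tanno's work.
Theorem~\ref{main} replaces closeness by the hypothesis of the classical
sphere theorem. Theorem~\ref{ricci} replaces it by a condition on the Ricci
tensor alone.

Recent results concern other models or competitors with additional
structure. Liu--Xu \cite{LX} proved that one Hodge spectrum determines
$\mathbb{CP}^m$ among K\"ahler manifolds. Liu--Xu--Zhi \cite{LXZ} proved
that one Hodge spectrum determines $\mathbb{RP}^n$ among all closed
manifolds, so the case $X=\mathbb{RP}^n$ of Theorem~\ref{main} is not new.
Their introduction also describes work of Nifa on space forms of even
order and of Li--Sun--Zhu on shrinking Ricci solitons. The proof for
$\mathbb{RP}^n$ ends with a rigidity theorem for metrics all of whose
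geodesics are closed. No such theorem holds on $S^n$, which carries
nonround Zoll metrics \cite[Chapter 4]{Besse}.

Inequality \eqref{mainineq} is a quantitative version, under pinching, of
Tani's theorem that a closed conformally flat manifold with constant scalar
curvature and positive Ricci curvature is a space form \cite{Tani}. The
operator $\cL$ and its positivity in positive curvature go back to
Berger--Ebin \cite{BE}. The device of testing a Bianchi identity against
the solution of an elliptic equation is that of De Lellis--Topping
\cite{DT}. They use a scalar equation to bound $\|\sigma\|$ by $\|E\|$ when
$\Ric\geq0$. Near the round metric and for constant scalar curvature,
Li--Qu--Wu \cite[Section 3]{LQW} bound $\|W\|$ by $\|E\|$. The spectral
problem requires a bound in the direction opposite to both of these, with
constants smaller than those occurring in $a_2$.

\section{The defect as a curvature integral}\label{sec:heat}

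By Tanno's theorem for $n\leq6$, we may assume $n\geq7$ in
Sections~\ref{sec:heat}--\ref{sec:ricci}. We work in orthonormal frames and
sum over repeated indices. Our signs are such that the unit sphere has
$R=G$, and
\[
 \Ric_{jl}=R_{ijil},\qquad
 (\nabla_i\nabla_j-\nabla_j\nabla_i)\alpha_k=R_{ijkm}\alpha_m .
\]
The skew part of a two-tensor $A$ is $A^-_{ij}=\frac12(A_{ij}-A_{ji})$.

\begin{lemma}\label{lem:defect}
The defect is
\begin{equation}\label{defectformula}
 \cD=\|T\|^2-\|B\|^2+\frac52\|\sigma\|^2
    =\|W\|^2+c_n\|\sigma\|^2-\frac{n-6}{n-2}\|E\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The heat coefficients are \cite{MS,BGM}
\[
 6a_1=\int_Ms,\qquad
 180a_2=\int_M\Bigl(|R|^2-|\Ric|^2+\frac52s^2\Bigr).
\]
Substitute \eqref{notation}. The terms linear in $T$ are constant multiples
of $\sigma$ and integrate to zero. The constant term integrates to
$36c_na_1^2/a_0$. This gives the first equality. The second follows from
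\begin{equation}\label{decomp}
 |T|^2=|W|^2+\frac4{n-2}|E|^2+\frac{2\sigma^2}{n(n-1)},\qquad
 |B|^2=|E|^2+\frac{\sigma^2}n .
\end{equation}
\end{proof}

Put $\widetilde B=B-\frac{\sigma}{2(n-1)}g$. We shall use the contracted
second Bianchi identity in the three standard forms
\begin{equation}\label{bianchi}
\begin{gathered}
 \nabla_lT_{ijkl}=\nabla_jB_{ik}-\nabla_iB_{jk},\qquad
 \nabla_jB_{jk}=\tfrac12\nabla_k\sigma,\\
 \nabla_lW_{ijkl}=\frac{n-3}{n-2}
   \bigl(\nabla_j\widetilde B_{ik}-\nabla_i\widetilde B_{jk}\bigr).
\end{gathered}
\end{equation}

\section{Integral identities for a trace-free symmetric tensor}
\label{sec:identities}

No curvature assumption is made in this section. Let $h$ be a smooth
trace-free symmetric two-tensor, and define
\begin{gather*}
 \Theta_{ijk}=\nabla_ih_{jk}-\nabla_jh_{ik},\qquad
 \omega_k=\nabla_ih_{ik},\qquad u=\nabla_k\omega_k,\qquad
 A_{jk}=-\nabla_i\Theta_{ijk},\\
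 F_{ijkl}=\nabla_l\Theta_{ijk}-\nabla_k\Theta_{ijl},\qquad
 P_{ijkl}=\tfrac18(F_{ijkl}+F_{klij}),\\
 Y_{lijk}=\nabla_l\Theta_{ijk}+\nabla_i\Theta_{jlk}+\nabla_j\Theta_{lik}.
\end{gather*}
The tensor $\Theta$ is skew in its first two indices, and
\begin{equation}\label{cyclic}
 \Theta_{ijk}+\Theta_{jki}+\Theta_{kij}=0,\qquad \Theta_{iji}=\omega_j .
\end{equation}
Commuting derivatives and using the first Bianchi identity gives
\begin{align}
 A_{jk}&=(\nabla^*\nabla h)_{jk}+\Ric_{jm}h_{mk}+R_{ijkm}h_{im}
          +\nabla_j\omega_k,\label{Aformula}\\
 Y_{lijk}&=R_{likm}h_{jm}+R_{ijkm}h_{lm}+R_{jlkm}h_{im}.\label{Yformula}
\end{align}
The right side of \eqref{Yformula} is unchanged when a multiple of $G$ is
added to $R$. We rewrite \eqref{Aformula} as
\begin{equation}\label{Asplit}
 A=\cL h+S+\nabla\omega,
\end{equation}
where
\[
 (\cL h)_{jk}=\bigl(\nabla^*\nabla h+\tfrac12(\Ric\,h+h\Ric)\bigr)_{jk}
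   +R_{ijkm}h_{im},\qquad S=\tfrac12(\Ric\,h-h\Ric).
\]
The tensor $S$ is skew. The operator $\cL$ is elliptic and self-adjoint on
trace-free symmetric tensors.

\subsection{The Bianchi identity in dual form}

\begin{lemma}\label{lem:pairings}
Put $Z=\ip A{\nabla\omega}$. Then
\begin{gather}
 \ip TP=\ip BA,\qquad \ip B{\nabla\omega}=\tfrac12\ip\sigma u,
   \label{dualT}\\
 \ip E{\cL h}=\frac{n-2}{n-3}\ip WP-\frac{n-2}{2(n-1)}\ip\sigma u,
   \label{dualW}\\
 \tfrac12\|\Theta\|^2+\|\omega\|^2=\ip{\cL h}h,\label{energy}\\
 Z=-\frac12\int_MR_{ijkm}\,\omega_k\Theta_{ijm},\label{Zformula}\\
 \|u\|^2=\|\nabla\omega\|^2-2\|(\nabla\omega)^-\|^2
    +\int_M\Ric(\omega,\omega).\label{unorm}
\end{gather}
\end{lemma}

\begin{proof}
By the symmetries of $T$ and by \eqref{bianchi},
\[
 \ip TP=\frac12\int_MT_{ijkl}\nabla_l\Theta_{ijk}
   =\int_M\nabla_iB_{jk}\,\Theta_{ijk}=\ip BA .
\]
The identity for $\nabla_jB_{jk}$ gives the second part of \eqref{dualT}.
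The same calculation with $W$ gives
$\ip WP=\frac{n-3}{n-2}\ip{\widetilde B}A$. By \eqref{Asplit} and
\eqref{dualT},
\[
 \ip{\widetilde B}A=\ip E{\cL h}
   +\Bigl(\frac12-\frac1{2(n-1)}\Bigr)\ip\sigma u,
\]
which proves \eqref{dualW}. Pairing \eqref{Asplit} with $h$ proves
\eqref{energy}, since $\ip Ah=\frac12\|\Theta\|^2$ and
$\ip{\nabla\omega}h=-\|\omega\|^2$. Next,
\[
 \nabla_jA_{jk}=\tfrac12[\nabla_i,\nabla_j]\Theta_{ijk}
   =\tfrac12R_{ijkm}\Theta_{ijm},
\]
because the two Ricci terms pair a symmetric tensor with a skew one. This
gives \eqref{Zformula}. Finally, \eqref{unorm} is the Bochner identity
$\int\nabla_i\omega_j\nabla_j\omega_i=\|u\|^2-\int\Ric(\omega,\omega)$.
\end{proof}

\subsection{The norm of the tensor paired with the curvature}

Introduce four quadratic expressions in $\Theta$:
\begin{align*}
 \rho_1&=\Ric_{im}\Theta_{ijk}\Theta_{mjk},&
 \rho_3&=\Ric_{km}\Theta_{ijk}\Theta_{ijm},\\
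 \cR&=R_{ijlm}\Theta_{ijk}\Theta_{lmk},&
 J&=R_{likm}\Theta_{ijk}\Theta_{ljm}.
\end{align*}

\begin{proposition}\label{prop:Pnorm}
One has
\begin{align}
 \|P\|^2&=\frac14\|A\|^2-\frac12\|A^-\|^2+\frac1{48}\|Y\|^2
   +\frac18\int_M(\rho_3-2\rho_1+\cR),\label{Pnorm}\\
 \|\nabla\Theta\|^2&=2\|A\|^2+\frac13\|Y\|^2
   -\int_M(2\rho_1-\cR+2J).\label{gradTheta}
\end{align}
\end{proposition}

\begin{proof}
\emph{The pointwise algebra.}
Set $X_1=\nabla_l\Theta_{ijk}\nabla_i\Theta_{ljk}$ and
$X_3=\nabla_l\Theta_{ijk}\nabla_k\Theta_{ijl}$. Expanding the squares gives
\begin{equation}\label{squares}
 |Y|^2=3|\nabla\Theta|^2-6X_1,\qquad |F|^2=2|\nabla\Theta|^2-2X_3 .
\end{equation}
By \eqref{cyclic}, $\Theta_{jlk}-\Theta_{jkl}=\Theta_{klj}$ and
$\Theta_{lik}-\Theta_{kil}=-\Theta_{kli}$. Hence
\[
 F_{ijkl}-F_{klij}=Y_{lijk}-Y_{kijl}.
\]
The tensor $Y$ is skew in its first three indices, and its total
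antisymmetrization vanishes by \eqref{cyclic}. This means that
$Y_{lijk}=Y_{kijl}+Y_{lkji}+Y_{likj}$. Contracting with $Y_{lijk}$ gives
$|Y|^2=3Y_{lijk}Y_{kijl}$. Thus the part of $F$ which is odd under
exchange of the two index pairs has squared norm $\frac13|Y|^2$. The even
part is $4P$. Using \eqref{squares}, we obtain
\begin{equation}\label{Ppointwise}
 16|P|^2=|F|^2-\tfrac13|Y|^2=\tfrac13|Y|^2+4X_1-2X_3 .
\end{equation}

\emph{Integration by parts.}
The relevant commutators are
\begin{align*}
 [\nabla_l,\nabla_i]\Theta_{ljk}
  &=\Ric_{im}\Theta_{mjk}+R_{lijm}\Theta_{lmk}+R_{likm}\Theta_{ljm},\\
 [\nabla_l,\nabla_k]\Theta_{ijl}
  &=\Ric_{km}\Theta_{ijm}+R_{lkim}\Theta_{mjl}+R_{lkjm}\Theta_{iml}.
\end{align*}
Contract both with $\Theta_{ijk}$. The terms in the first line give
$\rho_1$, $-\frac12\cR$ and $J$, the middle one by the first Bianchi
identity. After relabelling, those in the second line give $\rho_3$, $J$
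and $J$. Moreover, \eqref{cyclic} implies $\nabla_k\Theta_{ijk}=2A^-_{ij}$.
Therefore
\[
 \int_MX_1=\|A\|^2-\int_M\bigl(\rho_1-\tfrac12\cR+J\bigr),\qquad
 \int_MX_3=4\|A^-\|^2-\int_M(\rho_3+2J).
\]
Insert these in \eqref{Ppointwise} and \eqref{squares}. The term $J$
cancels from $4X_1-2X_3$, and the two formulas follow.
\end{proof}

\section{Quarter pinching controls the traceless Ricci tensor}
\label{sec:pinched}

The two sides of each inequality in Theorem~\ref{inequality} scale in the
same way. We therefore assume $1\leq K\leq4$.

\subsection{Pointwise estimates}

\begin{lemma}\label{lem:pointwise}
At every point,
\begin{align}
 |S|&\leq\tfrac32n|h|,\label{Sbound}\\
 |Y|^2&\leq\tfrac{27}2n^2|h|^2,\label{Ybound}\\
 -\tfrac12R_{ijkm}\omega_k\Theta_{ijm}
   &\leq\tfrac52|\omega|^2
     +\sqrt{3/8}\,\bigl(n+\tfrac12\bigr)|\omega||\Theta|,\label{Zbound}\\
 \rho_3-2\rho_1+\cR&\leq\tfrac12(5n+7)|\Theta|^2.\label{Cbound}
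\end{align}
\end{lemma}

\begin{proof}
The eigenvalues of $\Ric$ lie in $[n-1,4(n-1)]$. Writing $S$ in a basis of
eigenvectors gives \eqref{Sbound}. Put $U=R-\frac52G$. For a unit vector
$v$, the symmetric form $U(\cdot,v,\cdot,v)$ annihilates $v$, and pinching
gives
\begin{equation}\label{jacobi}
 \|U(\cdot,v,\cdot,v)\|_{\mathrm{op}}\leq\tfrac32 .
\end{equation}

\emph{The bound for $Y$.}
Diagonalize $h$, with eigenvalues $h_i$. By \eqref{Yformula}, with no
summation,
\[
 Y_{lijk}=\alpha h_j+\beta h_l+\gamma h_i,\qquad
 \alpha=U_{likj},\quad\beta=U_{ijkl},\quad\gamma=U_{jlki}.
\]
Since $\alpha+\beta+\gamma=0$, the square of this expression equals
\[
 -\alpha\beta(h_j-h_l)^2-\beta\gamma(h_l-h_i)^2-\gamma\alpha(h_i-h_j)^2 .
\]
The three terms have the same sum over all indices. For fixed $l,j$, let
$N^{lj}$ be the matrix $N^{lj}_{ik}=U_{lijk}$. Then $\alpha=-N^{lj}_{ik}$
and $\beta=N^{lj}_{ki}$, so
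\[
 |Y|^2=3\sum_{l,j}(h_j-h_l)^2\tr\bigl((N^{lj})^2\bigr).
\]
The quadratic form of $N^{lj}$ is $v\mapsto U(e_l,v,e_j,v)$. By
\eqref{jacobi}, the symmetric part of $N^{lj}$ has operator norm at most
$\frac32$. The skew part contributes nonpositively to the trace of the
square, so this trace is at most $\frac94n$. Since $h$ is trace-free,
\begin{equation}\label{differences}
 \sum_{l,j}(h_j-h_l)^2=2n|h|^2,
\end{equation}
and \eqref{Ybound} follows.

\emph{The mixed term.}
By \eqref{cyclic}, $G_{ijkm}\Theta_{ijm}=-2\omega_k$. Thus $\frac52G$
contributes $\frac52|\omega|^2$ to \eqref{Zbound}. Set
$\Xi_{ijm}=U_{ijkm}\omega_k$. This tensor is skew in $i,j$ and has zero
cyclic sum, so $\Xi_{ijm}\Xi_{imj}=\frac12|\Xi|^2$. Its symmetrization in
$j,m$ therefore has squared norm $\frac34|\Xi|^2$. For a symmetric form
$q$, the mean of $q(v,v)^2$ over unit vectors is
$(2|q|^2+(\tr q)^2)/(n(n+2))$. On the other hand, \eqref{jacobi} gives
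\[
 \sum_i(\Xi_{ijm}v_jv_m)^2\leq\tfrac94\bigl(|\omega|^2-\omega(v)^2\bigr).
\]
Averaging over $v$, we find
\[
 \frac{3|\Xi|^2}{2n(n+2)}\leq\frac94\cdot\frac{n-1}n|\omega|^2 .
\]
Hence $|\Xi|^2\leq\frac32(n+\frac12)^2|\omega|^2$, which proves
\eqref{Zbound}.

\emph{The terms quadratic in $\Theta$.}
Berger's inequality \cite{BergerPinch} states that
$|R(e_1,e_2,e_3,e_4)|\leq\frac23(\max K-\min K)$ for orthonormal
$e_1,\dots,e_4$. Here the bound is $2$. Write a two-form in the normal form
\[
 \varphi=\sum_{p=1}^{\ell}t_p(e_{2p-1}\otimes e_{2p}-e_{2p}\otimes e_{2p-1}),
 \qquad \ell=\lfloor n/2\rfloor .
\]
Then $|\varphi|^2=2\sum t_p^2$, and
\[
 R_{ijlm}\varphi_{ij}\varphi_{lm}
 \leq4\Bigl(4\sum_pt_p^2+2\sum_{p\ne q}|t_pt_q|\Bigr)
 \leq(4\ell+4)|\varphi|^2 .
\]
Applied to each $\Theta(\cdot,\cdot,e_k)$, this gives
$\cR\leq(2n+4)|\Theta|^2$.

Now write $\Ric=(n-1)g+\Ric'$, where $0\leq\Ric'\leq3(n-1)g$, and define
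$\rho_1',\rho_3'$ using $\Ric'$. By \eqref{cyclic},
$\Theta_{ijk}=\Theta_{kji}-\Theta_{kij}$. Hence
$|\Theta(\cdot,\cdot,e)|\leq2|\Theta(e,\cdot,\cdot)|$ for every vector $e$,
and so $\rho_3'\leq4\rho_1'$. It follows that
\[
 \rho_3-2\rho_1\leq-(n-1)|\Theta|^2+\tfrac12\rho_3'
   \leq\tfrac12(n-1)|\Theta|^2 .
\]
Adding the bound for $\cR$ proves \eqref{Cbound}.
\end{proof}

\subsection{The integral inequality}

\begin{proof}[Proof of Theorem~\ref{inequality}]
To prove \eqref{mainineq} we may assume $E\not\equiv0$. The identities of
Section~\ref{sec:identities} remain valid when the volume measure is
multiplied by a constant. We choose that constant so that $\|E\|=1$.

\emph{Step 1: the test tensor.}
In a frame diagonalizing a trace-free symmetric tensor $h$, the zero-order
part of $\cL h$, contracted with $h$, equals
$\frac12\sum_{i\ne j}K(e_i,e_j)(h_i-h_j)^2$. By \eqref{differences},
\begin{equation}\label{coercive}
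 \ip{\cL h}h\geq\|\nabla h\|^2+n\|h\|^2 .
\end{equation}
Thus $\cL h=E$ has a unique smooth trace-free symmetric solution. For this
solution put
\[
 x=\sqrt n\,\|\Theta\|,\qquad y=n\|h\|,\qquad z=\sqrt n\,\|\omega\| .
\]
We have $\ip{\cL h}h\leq y/n$. Also $|\Theta|^2\leq3|\nabla h|^2$, because
\[
 3|\nabla h|^2-|\Theta|^2
 =\tfrac13\sum_{i,j,k}(\nabla_ih_{jk}+\nabla_jh_{ki}+\nabla_kh_{ij})^2 .
\]
Hence \eqref{coercive} and \eqref{energy} give
\begin{equation}\label{constraints}
 0\leq y\leq1,\qquad x^2\leq3(y-y^2),\qquad \tfrac12x^2+z^2\leq y .
\end{equation}

\emph{Step 2: an exact combination of the two norms.}
Put $r=1-2/n$ and $p=-\ip E{\nabla\omega}$. By \eqref{dualT},
\begin{equation}\label{pformula}
 p=-\frac r2\ip\sigma u .
\end{equation}
Equation \eqref{Asplit} reads $A=E+S+\nabla\omega$, so
$(\nabla\omega)^-=A^--S$. Pairing it with $A$ and with $\nabla\omega$ gives
\[
 \|A\|^2=1-p+Z+\ip{A^-}S,\qquad
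 \|\nabla\omega\|^2=p+Z-\ip S{A^--S}.
\]
Define
\[
 \Gamma=\|P\|^2+\frac1{11}\|u\|^2+\frac7{44}p .
\]
On substituting \eqref{Pnorm} and \eqref{unorm}, the terms in $p$ cancel:
\begin{equation}\label{Gamma}
 \Gamma=\frac14+\frac{15}{44}Z+\frac1{11}\int_M\Ric(\omega,\omega)
  +\frac1{48}\|Y\|^2+\frac18\int_M(\rho_3-2\rho_1+\cR)+Q .
\end{equation}
Here, by completing the square in $A^-$,
\[
 Q=-\frac{15}{22}\|A^-\|^2+\frac{23}{44}\ip{A^-}S-\frac1{11}\|S\|^2
  \leq\frac{49}{5280}\|S\|^2\leq\frac1{100}\|S\|^2 .
\]

\emph{Step 3: a bound independent of the dimension.}
Apply Lemma~\ref{lem:pointwise} and $\Ric\leq4ng$ to \eqref{Gamma}. Since
$\frac{15}{44}\sqrt{3/8}<0.209$ and $\frac9{32}+\frac9{400}<0.304$, we
obtain $\Gamma\leq\Gamma_0+\Gamma_1/n$, where
\begin{align*}
 \Gamma_0&=\frac14+\frac5{16}x^2+0.209\,xz+\frac4{11}z^2+0.304\,y^2,\\
 \Gamma_1&=\frac7{16}x^2+0.105\,xz+\frac{75}{88}z^2 .
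\end{align*}
As $\frac12x^2+z^2\leq1$, we have $\Gamma_1\leq\frac78+0.105<1$. For
$\Gamma_0$, use $0.209\,xz\leq0.219\,x^2+0.05\,z^2$, and then the third and
second inequalities in \eqref{constraints}:
\begin{align*}
 \Gamma_0&\leq0.25+0.532\,x^2+0.414\,z^2+0.304\,y^2\\
  &\leq0.25+0.325\,x^2+0.414\,y+0.304\,y^2\\
  &\leq0.25+1.389\,y-0.671\,y^2 .
\end{align*}
The last polynomial increases on $[0,1]$ and equals $0.968$ at $y=1$.
Consequently
\begin{equation}\label{Gammabound}
 r\Gamma\leq\Bigl(1-\frac2n\Bigr)\Bigl(0.97+\frac1n\Bigr)\leq0.97 .
\end{equation}

\emph{Step 4: duality.}
By \eqref{dualW}, \eqref{pformula} and Young's inequality,
\begin{align*}
 2&=\frac{2(n-2)}{n-3}\ip WP+\frac{2n}{n-1}p
  \leq\frac{n(n-2)}{(n-3)^2}\|W\|^2+r\|P\|^2+\frac{2n}{n-1}p\\
  &=\frac{n(n-2)}{(n-3)^2}\|W\|^2+r\Gamma+bp-\frac r{11}\|u\|^2,
\end{align*}
where $b=\frac{2n}{n-1}-\frac{7r}{44}>0$. Since
$|p|\leq\frac r2\|\sigma\|\|u\|$, the sum of the last two terms is at most
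$\frac{11}{16}rb^2\|\sigma\|^2$. For $n\geq7$,
\[
 \sqrt r\,b=\frac{2\sqrt{n(n-2)}}{n-1}-\frac7{44}r^{3/2}
  \leq2-\frac7{44}\Bigl(\frac57\Bigr)^{3/2}<1.905 ,
\]
so $\frac{11}{16}rb^2<\frac52$. Together with \eqref{Gammabound}, this
proves \eqref{mainineq}.

\emph{Step 5: the defect.}
Return to the Riemannian measure, and put
$\Lambda=\|W\|^2+c_n\|\sigma\|^2$. Multiply \eqref{mainineq} by
$(n-6)/(n-2)$. Since $n(n-6)<(n-3)^2$ and $\frac52\cdot\frac{n-6}{n-2}<c_n$,
\[
 \frac{n-6}{n-2}\|E\|^2\leq\frac{100}{103}\Lambda .
\]
By \eqref{defectformula}, $\cD\geq\frac3{103}\Lambda$. On the other hand,
\eqref{decomp} and \eqref{mainineq} give
\[
 \|T\|^2\leq\Bigl(1+\frac{4n}{(n-3)^2}\Bigr)\|W\|^2
   +\Bigl(\frac{10}{n-2}+\frac2{n(n-1)}\Bigr)\|\sigma\|^2
   \leq\frac{11}4\Lambda .
\]
Hence $\cD\geq\frac{12}{1133}\|T\|^2\geq\frac1{100}\|T\|^2$.
\end{proof}

\subsection{Application to spheres and space forms}

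Suppose that a quarter-pinched manifold $M$, now with its original scale,
is isospectral to a manifold of constant curvature $1$. Then $\kappa=1$ and
$\cD=0$, so Theorem~\ref{inequality} gives $R=G$. This proves the first
part of Theorem~\ref{main}.

It follows that $M$ is a quotient of the unit sphere by a freely acting
group of isometries of order $\Vol(S^n)/\Vol(M)$. If
$\Spec(M)=\Spec(S^n)$, the group is trivial. If
$\Spec(M)=\Spec(\mathbb{RP}^n)$, it has order two and is $\{\pm I\}$.
After rescaling, this proves the second part for round spheres and real
projective spaces.

\section{A bounded test tensor replaces the pinching}\label{sec:ricci}

\begin{proposition}\label{prop:gap}
There is an absolute constant $\varepsilon>0$ with the following property.
If $n\geq7$, $\kappa=1$, and
\begin{equation}\label{gap}
 |E|\leq\varepsilon n+|\sigma|
\end{equation}
at every point, then $\cD\geq\frac15\|R-G\|^2$.
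\end{proposition}

\begin{proof}
Let $0<\varepsilon\leq1$ and put $e^2=\|T\|^2+\|B\|^2+\|\sigma\|^2$. Below,
$C$ and the constants implicit in $O(\cdot)$ are absolute. No factor of $n$
enters the error terms. Each of them is a contraction in which no tensor
is traced with itself, so Cauchy--Schwarz bounds it by the product of the
norms of its factors.

\emph{Step 1: truncation.}
Multiplying $E$ by a smooth function of $|E|^2$ with values in $[0,1]$, we
obtain a tensor $E'$ such that
\[
 \min\{|E|,\varepsilon n\}\leq|E'|\leq2\varepsilon n .
\]
By \eqref{gap}, $|E-E'|\leq|\sigma|$. Let $h$ be the trace-free symmetric
solution of $(\nabla^*\nabla+n)h=E'$. At a maximum of $|h|$, the contraction
of $\nabla^*\nabla h$ with $h$ is nonnegative. This gives the first of the
bounds
\begin{equation}\label{hsmall}
 |h|\leq2\varepsilon,\qquad n\|h\|\leq\|E'\|\leq e ,
\end{equation}
and the second follows from $\nabla^*\nabla\geq0$. Substituting $R=G+T$ in
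\eqref{Aformula} gives
\[
 A=E'+H+\nabla\omega,\qquad H_{jk}=B_{jm}h_{mk}+T_{ijkm}h_{im}.
\]
By \eqref{Yformula} and \eqref{hsmall}, $\|H\|+\|Y\|\leq C\varepsilon e$.
Since $\ip{\cL h}h=\ip{E'+H}h$, equation \eqref{energy} yields
\begin{equation}\label{omegasmall}
 n\|\omega\|^2\leq\|E'\|^2+C\varepsilon e^2 .
\end{equation}

\emph{Step 2: interpolation.}
Put $m=e+\|\nabla\omega\|+\|\nabla\Theta\|$, so that $\|A\|\leq Cm$. We
integrate by parts as in the Gagliardo--Nirenberg inequality:
\begin{align*}
 \int_M|\omega|^4&=-\int_Mh_{ik}\nabla_i\bigl(|\omega|^2\omega_k\bigr)
   \leq6\varepsilon\int_M|\omega|^2|\nabla\omega|,\\
 \int_M|\Theta|^4&=-2\int_Mh_{jk}\nabla_i\bigl(|\Theta|^2\Theta_{ijk}\bigr)
   \leq4\varepsilon\int_M|\Theta|^2\bigl(|A|+2|\nabla\Theta|\bigr).
\end{align*}
Thus the $L^2$ norms of $|\omega|^2$ and $|\Theta|^2$ are at most
$C\varepsilon m$, and
\[
 \int_M(|T|+|B|)\bigl(|\omega|^2+|\Theta|^2\bigr)\leq C\varepsilon em .
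\]
We may therefore replace $R$ by $G$ in the curvature integrals in
\eqref{Zformula}--\eqref{gradTheta}, with error $O(\varepsilon em)$. For
$R=G$ one has
\[
 \rho_1=\rho_3=(n-1)|\Theta|^2,\qquad \cR=2|\Theta|^2,\qquad
 J=\tfrac12|\Theta|^2-|\omega|^2 ,
\]
and the right side of \eqref{Zformula} is $\|\omega\|^2$. Expanding
$\|A-\nabla\omega\|^2=\|E'+H\|^2$ and discarding nonpositive terms, we obtain
\begin{equation}\label{fourbounds}
\begin{aligned}
 \|A\|^2+\|\nabla\omega\|^2&\leq\|E'\|^2+2\|\omega\|^2+C\varepsilon em,\\
 \|\nabla\Theta\|^2&\leq2\|A\|^2+2\|\omega\|^2+C\varepsilon em,\\
 4\|P\|^2&\leq\|A\|^2+C\varepsilon em,\\
 \|u\|^2&\leq\|\nabla\omega\|^2+(n-1)\|\omega\|^2+C\varepsilon em .
\end{aligned}
\end{equation}
The first two lines and \eqref{omegasmall} give $m^2\leq Ce^2+Cem$, whence
$m\leq Ce$. The first, third and fourth lines then give
\begin{equation}\label{Pusmall}
 4\|P\|^2+\|u\|^2\leq\|E'\|^2+(n+1)\|\omega\|^2+C\varepsilon e^2
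   \leq3\|E'\|^2+C\varepsilon e^2 .
\end{equation}

\emph{Step 3: duality.}
By \eqref{dualT},
\begin{align*}
 2\ip E{E'}&=2\ip TP-\ip\sigma u+O(\varepsilon e^2)\\
  &\leq\tfrac34\bigl(\|T\|^2+\|\sigma\|^2\bigr)
     +\tfrac13\bigl(4\|P\|^2+\|u\|^2\bigr)+C\varepsilon e^2 .
\end{align*}
Now $\|E\|^2=2\ip E{E'}-\|E'\|^2+\|E-E'\|^2$. Using \eqref{Pusmall},
$\|E-E'\|\leq\|\sigma\|$ and $n\geq7$, we find
\[
 \|B\|^2=\|E\|^2+\tfrac1n\|\sigma\|^2
  \leq\tfrac34\|T\|^2+\tfrac{19}{10}\|\sigma\|^2+C\varepsilon e^2 .
\]
For a sufficiently small absolute $\varepsilon$, this implies
$\|B\|^2\leq\frac45\|T\|^2+2\|\sigma\|^2$. The first expression in
\eqref{defectformula} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ricci}]
Isospectrality gives $\kappa=1$ and $\cD=0$. The third condition clearly
implies \eqref{gap}. Under either of the first two, one of the tensors
$B'=\varepsilon g\pm B$ is nonnegative. Its trace-free part is $\pm E$, so
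\[
 |E|\leq|B'|\leq\tr B'\leq\varepsilon n+|\sigma| .
\]
Proposition~\ref{prop:gap} gives $R=G$. When the model is $S^n$, equality of
volumes shows that $M$ is simply connected.
\end{proof}

\section{Periodicity identifies the projective spaces}\label{sec:projective}

It remains to prove Theorem~\ref{main} when $X$ is $\mathbb{CP}^m$ or
$\mathbb{HP}^m$ with $m\geq2$, or the Cayley plane. Let $d\in\{2,4,8\}$ be
the real dimension of the underlying algebra. Then $n$ is even and
$n\geq2d$. Normalize $X$ so that its curvatures fill $[1,4]$. Its geodesics
have length $\pi$ and its Ricci curvature is $n+3d-4$. Its eigenvalues are
$4k(k+\nu)$, $k\geq0$, where $\nu=(n+d-2)/2$ is an integer \cite{Besse}.
In polar coordinates,
\[
 \Vol(X)=\Vol(S^{n-1})\int_0^{\pi/2}\sin^{n-1}t\,\cos^{d-1}t\,dt .
\]
Replacing the exponent $d-1$ by $n-1$ and by $0$ gives
\begin{equation}\label{volumes}
 2^{-n}\Vol(S^n)<\Vol(X)<\tfrac12\Vol(S^n).
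\end{equation}

\subsection{The spectrum closes all geodesics}

That clustering of eigenvalues forces periodicity goes back to
Duistermaat--Guillemin \cite{DG}. We use the argument by compactness and
Egorov's theorem in the form given by Liu--Xu \cite{LX}.

Let $\Spec(M)=\Spec(X)$ and $V=e^{i\pi\sqrt\Delta}$. Since
$\sqrt{4k(k+\nu)}=2k+\nu+O(k^{-1})$, the operator $V-(-1)^\nu I$ is compact.
Hence $V^*\Psi V-\Psi$ is compact for every classical pseudodifferential
operator $\Psi$ of order zero. By Egorov's theorem, this difference is again
such an operator. Its principal symbol is $\psi\circ\Phi^\pi-\psi$, where
$\psi$ is the principal symbol of $\Psi$ and $\Phi^t$ is the geodesic flow.
Compactness forces this symbol to vanish. As $\psi$ is an arbitrary smooth
function on the unit cosphere bundle, $\Phi^\pi$ is the identity.

\subsection{The universal cover is the model}

Assume now that $M$ is also quarter-pinched. By Synge's theorem, $\pi_1(M)$
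has order $q\leq2$. Hence every geodesic of the universal cover
$\widetilde M$ is $2\pi$-periodic. We use three known results.
\begin{enumerate}
\item A simply connected quarter-pinched manifold of even dimension is
homeomorphic to a sphere or isometric to a compact rank-one symmetric space
(Berger \cite{BergerQuarter}; see also \cite[Chapter 6]{CE}).
\item If a manifold is homeomorphic to $S^n$, $n\geq4$, and all its geodesics
are closed, then they have the same least period $L$ (Radeschi--Wilking
\cite[Theorem A]{RW}).
\item If in addition $n$ is even, the volume of that manifold is
$(L/2\pi)^n\Vol(S^n)$ (Weinstein \cite{Weinstein}; see also
\cite[Chapter 2]{Besse}). The proof uses only the integral cohomology of the
unit tangent bundle, so the smooth structure plays no role.
\end{enumerate}

Suppose that $\widetilde M$ is homeomorphic to a sphere. Then $L=2\pi/j$ for
a positive integer $j$, and
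\[
 \frac{\Vol(X)}{\Vol(S^n)}=\frac{\Vol(M)}{\Vol(S^n)}=\frac1{qj^n}.
\]
This number is at least $\frac12$ if $j=1$, and at most $2^{-n}$ if $j\geq2$.
Both cases contradict \eqref{volumes}.

Thus $\widetilde M$ is a projective space over an algebra of dimension
$d'\in\{2,4,8\}$, with $n\geq2d'$ and with geodesics of length $2\pi/j$ for
some positive integer $j$. Equality of $a_1/a_0$ gives
\[
 n+3d-4=\frac{j^2}4\,(n+3d'-4).
\]
Both $n+3d-4$ and $n+3d'-4$ lie in $[n+2,2(n+2)]$. Hence $j=2$ and $d'=d$, so
$\widetilde M$ is isometric to $X$. Equality of volumes gives $q=1$. This
completes the proof of Theorem~\ref{main}.

\section{Consequences: a sharp heat inequality, spectral tails, and the
conformal Laplacian}\label{sec:consequences}

In this section $n\geq7$. Call $M$ \emph{admissible} if it is
quarter-pinched, or if $\kappa=1$ and \eqref{gap} holds with the constant of
Proposition~\ref{prop:gap}.

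\subsection{Rigidity from three coefficients}

\begin{proposition}\label{prop:three}
Every admissible manifold satisfies
\[
 5a_0a_2-c_na_1^2\geq\frac{a_0}{3600}\int_M|R-\kappa G|^2 .
\]
In particular $5a_0a_2\geq c_na_1^2$, with equality exactly for constant
curvature. An admissible manifold whose spectrum differs from that of $S^n$
in only finitely many eigenvalues is isometric to $S^n$.
\end{proposition}

\begin{proof}
The left side is $a_0\cD/36$, so Theorem~\ref{inequality} and
Proposition~\ref{prop:gap} give the inequality. For the last assertion we
argue as in the spectral-tail result of \cite{LX}. The two heat traces differ
by a function that is bounded as $t\downarrow0$, whereas $t^{2-n/2}$ is
unbounded. Hence $a_0,a_1,a_2$ agree with those of $S^n$.
\end{proof}

\subsection{The conformal Laplacian}

\begin{proposition}
Let $c=\frac{n-2}{4(n-1)}$. If $M$ is admissible and $\Delta+cs$ has the same
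spectrum on $M$ as on $S^n$, then $M$ is isometric to $S^n$.
\end{proposition}

\begin{proof}
The first two heat coefficients of $\Delta+cs$ are $\Vol(M)$ and
$(\frac16-c)\int_Ms$. Since $c\ne\frac16$, the mean of $s$ is $n(n-1)$. The
Rayleigh quotient of a constant function is then $cn(n-1)$, which is the
lowest eigenvalue. So the constants are eigenfunctions, and $s$ is constant.
It follows that $\Spec(M)=\Spec(S^n)$, and Proposition~\ref{prop:three}
applies.
\end{proof}

\subsection{The role of the curvature hypotheses}

Consider the product $S^{n-1}\times S^1$, scaled so that $\kappa=1$. Its
Ricci eigenvalues are $n$, with multiplicity $n-1$, and $0$. It has $K\geq0$,
$W=0$, $\sigma=0$ and $|E|^2=n(n-1)$, so $\cD<0$ by \eqref{defectformula}.
Thus Theorem~\ref{inequality} does not extend to nonnegative sectional
curvature. Likewise, Proposition~\ref{prop:gap} fails for $\varepsilon=1$ in
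every dimension $n\geq7$, so its constant cannot grow with $n$.

This product is not isospectral to a sphere. It shows only that $\cD$ has no
sign in general. We make no claim that the pinching ratio $4$ in
Theorem~\ref{inequality} is optimal.

\end{document}
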